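\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[a4paper]{geometry}

\def\eps{\varepsilon}
\def\le{\leqslant}
\def\ge{\geqslant}
\def\RR{\mathbb{R}}
\def\PP{\mathbb{P}}
\def\ZZ{\mathbb{Z}}
\newcommand{\tri}{\mathbin{\triangle}}
\newcommand{\sm}{\gamma_{\mathrm{sm}}}
\setlist[enumerate]{label=\textup{(\roman*)}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\title{On sets defining a subcubic number of ordinary circles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A circle is ordinary for a set $P$ of $n$ points in the plane if exactly three points of $P$ lie on it. We show that if $P$ spans at most $Kn^2$ ordinary circles, where $K\ge1$, then up to inversions and similarities $P$ differs in $O(K)$ points from a subset of a line, a coset on a circular cubic, or a double polygon. No relation between $K$ and $n$ is assumed. Previously this was known for $K\le cn^{1/8}$, and in a weaker form for $K=o(n^{1/7})$. We deduce an asymptotic formula for the number of ordinary circles of every set that spans $o(n^3)$ of them.

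The main step is to remove the hypothesis $n\ge\exp\exp(CK^C)$ from Green and Tao's structure theorem for sets with at most $Kn$ ordinary lines. In particular, a set with $o(n^2)$ ordinary lines has all but $o(n)$ of its points on a cubic curve, which answers a question raised by Green and Tao.
\end{abstract}

\section{Introduction}

\subsection{Background}

Let $P$ be a set of $n$ points in the plane. A line is \emph{ordinary} if it contains exactly two points of $P$, and a circle is \emph{ordinary} if it contains exactly three. Green and Tao \cite{GT} found the minimum number of ordinary lines of a large non-collinear set by means of a structure theorem. If $P$ spans at most $Kn$ ordinary lines and $n\ge\exp\exp(CK^C)$, then $P$ is within $O(K)$ points of one of three explicit types of configuration. In the remark after \cite[Corollary~1.6]{GT} they raise the possibility that every set with $o(n^2)$ ordinary lines is within $o(n)$ points of such a configuration.

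The study of ordinary circles began with Elliott \cite{E}, who proved a quadratic lower bound for sets not contained in a line or a circle. After improvements of the constant (see \cite{Z}), Lin, Makhul, Nassajian Mojarrad, Schicho, Swanepoel and de Zeeuw \cite{L+} determined the minimum, which is $\frac14n^2-O(n)$, for large $n$. They also described the sets with fewer than $\frac12n^2-Cn$ ordinary circles. Their main tool is a structure theorem for sets with at most $Kn^2$ ordinary circles \cite[Theorem~1.5]{L+}, which inherits the doubly exponential condition on $n$.

That condition has been relaxed through work on ordinary planes in $3$-space. Ball \cite{Ba} showed that all but $O(K)$ points lie on a curve of degree at most four if $K=o(n^{1/7})$. Lin and Swanepoel \cite[Corollary~1.2]{LS} obtained the full structure theorem for $n\ge CK^8$. To our knowledge these are the best previous results. They apply to sets with at most about $n^{2+1/7}$ ordinary circles, out of a possible $\binom n3$.

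We prove both structure theorems, for circles and for lines, over the whole range of $K$. We do not compute the absolute constants, and we do not address the exact minimum for small $n$.

\subsection{Results}

Throughout, $O(f)$ denotes a quantity of absolute value at most $Cf$ for an absolute constant $C$. Two sets \emph{differ in $k$ points} if their symmetric difference has size $k$. A \emph{generalised circle} is a circle, or a line together with the point $\infty$. It is \emph{ordinary} if it contains exactly three points of $P$.

Our results refer to three kinds of finite set $S\subset\RR^2\cup\{\infty\}$, each lying on a curve $\Gamma$. Up to inversions and similarities, they are the subsets of a generalised circle, the \emph{circular cosets} on a circular cubic, and the \emph{double polygons} on two concentric circles. We call these sets \emph{models}. They are the configurations of \cite{L+}, and we recall them in Section~\ref{sec:constr}.

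\begin{theorem}[Ordinary circles]\label{thm:main}
Let $P$ be a set of $n$ points in $\RR^2$ spanning exactly $t$ ordinary circles, and put $K=1+t/n^2$.
\begin{enumerate}
\item There is a model $S$, on a curve $\Gamma$, such that $|P\tri S|=O(K)$ and
\[t=wn^2+O(K^2n+Kn^{11/6}).\]
Here, with $a=|(S\setminus P)\cap\RR^2|$, $b=|P\setminus\Gamma|$ and $c=|(P\cap\Gamma)\setminus S|$,
\[
w=\begin{cases}
\frac12b&\text{if $\Gamma$ is a generalised circle and $S=P\cap\Gamma$,}\\[2pt]
\frac12+\frac16a+\frac12b+\frac12c&\text{if $S$ is a circular coset,}\\[2pt]
\frac14+\frac18a+\frac12b+\frac38c&\text{if $S$ is a double polygon.}
\end{cases}
\]
\item If $t=o(n^3)$ as $n\to\infty$, then all but at most $(2+o(1))t/n^2$ points of $P$ lie on a bicircular quartic. The constant $2$ is best possible.
\end{enumerate}
\end{theorem}

The only values of $w$ strictly between $0$ and $\frac12$ are $\frac14$ and $\frac38$. They correspond to the sets described in \cite[Theorem~1.1(ii)]{L+}, and Theorem~\ref{thm:main} continues that description to all sets with $o(n^3)$ ordinary circles.

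The maximum number of generalised circles through exactly four of $n$ points is $\frac1{24}n^3-O(n^2)$ by \cite[Theorem~1.3]{L+}. We obtain stability for this problem at every distance from the maximum.

\begin{theorem}[$4$-point generalised circles]\label{thm:orchard}
Let $K\ge1$. A set of $n$ points in $\RR^2$ with at least $\frac1{24}n^3-Kn^2$ $4$-point generalised circles differs in $O(K)$ points from a circular coset.
\end{theorem}

Both theorems follow from the next one, which is \cite[Theorem~1.5]{L+} with no condition on $n$.

\begin{theorem}[Structure theorem for circles]\label{thm:circles}
Let $K\ge1$. A set of $n$ points in $\RR^2$ with at most $Kn^2$ ordinary generalised circles differs in $O(K)$ points from one of the following:
\begin{enumerate}
\item a subset of a generalised circle;
\item a circular coset;
\item a double polygon.
\end{enumerate}
Conversely, a set of $n$ points that differs in $O(K)$ points from one of these has $O(Kn^2)$ ordinary generalised circles.
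\end{theorem}

Since at most $n^2/6$ lines contain exactly three points, it makes no difference here whether we count ordinary circles or ordinary generalised circles. Most of our work goes into the corresponding statement for lines, which is \cite[Theorem~1.5]{GT} with no condition on $n$.

\begin{theorem}[Structure theorem for lines]\label{thm:lines}
Let $K\ge1$. A set of $n$ points in $\RR\PP^2$ with at most $Kn$ ordinary lines differs in $O(K)$ points from one of the following:
\begin{enumerate}
\item a subset of a line;
\item a coset $H+x$, with $3x\in H$, of a finite subgroup $H$ of a smooth or acnodal cubic;
\item a B\"or\"oczky set.
\end{enumerate}
\end{theorem}

The proof starts as in \cite{GT}. By Euler's formula, the dual arrangement looks like a triangular grid near most of its vertices, and each such grid comes from points on a cubic. When $K$ is proportional to $n$, this only gives grids of bounded size. Our new step is to find one vertex around which defects are rare at \emph{every} scale, using a maximal inequality in coordinates that come from ham-sandwich cuts. We then follow the cubic of this vertex from scale to scale until it contains a positive proportion of the points.

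Sections~\ref{sec:curves} and~\ref{sec:constr} collect facts about curves and describe the constructions. In Section~\ref{sec:dual} we find the special vertex. Theorems~\ref{thm:lines} and~\ref{thm:circles} are proved in Section~\ref{sec:structure}, and Theorems~\ref{thm:main} and~\ref{thm:orchard} in Section~\ref{sec:extremal}.

\section{Circular curves and groups}\label{sec:curves}

\subsection{Inversion}

We write $I_q$ for inversion in the unit circle with centre $q$. An \emph{inversive map} is a composition of inversions and similarities. These maps act on $\RR^2\cup\{\infty\}$ and permute the generalised circles. Any two disjoint generalised circles can be sent to concentric circles by such a map.

A real curve is \emph{circular} if it passes through the points $[\pm i:1:0]$. A \emph{bicircular quartic} is the zero set of a non-zero polynomial
\[\lambda_0(x^2+y^2)^2+(\lambda_1x+\lambda_2y)(x^2+y^2)+f(x,y),\qquad\deg f\le2.\]
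As in \cite{L+}, we allow $\lambda_0=0$. This class is invariant under inversive maps, and it includes circular cubics and unions of at most two generalised circles. We need the following cases of \cite[Lemma~2.5]{L+}.

\begin{lemma}\label{lem:inv}
Let $\gamma$ be an irreducible real curve and let $q\in\RR^2$.
\begin{enumerate}
\item If $\gamma$ is a non-circular conic or a circular cubic, and $q\notin\gamma$, then $I_q(\gamma)$ is irreducible of degree four.
\item If $\gamma$ is a non-circular cubic and $q$ is a smooth point of $\gamma$, then $I_q(\gamma)$ is irreducible of degree five.
\end{enumerate}
\end{lemma}

\subsection{Groups}

The following facts are classical; see \cite[Sections~2 and~7]{GT} and \cite[Section~3]{L+}. Intersections are counted with multiplicity.

\paragraph{Irreducible cubics.}
The smooth real points of an irreducible cubic $\gamma$ form an abelian group $\sm$, in which $a,b,c$ are cut out by a line if and only if $a+b+c=0$. The group is $\RR/\ZZ$ or $\RR/\ZZ\times\ZZ_2$ if $\gamma$ is smooth or acnodal, and $\RR$ or $\RR\times\ZZ_2$ otherwise. If $\gamma$ is circular, it has one real point $o$ at infinity, which we identify with $\infty$. Then $a,b,c,d\in\sm$ are cut out by a generalised circle if and only if
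\begin{equation}\label{eq:four}
a+b+c+d=o.
\end{equation}
This is \cite[Proposition~3.2]{L+}, where the group law is translated to have identity $o$.

\paragraph{A conic and a line.}
Let $\sigma$ be an irreducible conic with real points, and let $L$ be a line. Each of $\sigma\setminus L$ and $L\setminus\sigma$ can be identified with the same group, so that $a,b\in\sigma\setminus L$ and $c\in L\setminus\sigma$ are collinear if and only if $a+b+c=0$. The group is $\RR/\ZZ$ if $\sigma$ and $L$ have no common real point, and $\RR$ or $\RR\times\ZZ_2$ otherwise.

\paragraph{Concentric circles.}
Let $\sigma_1,\sigma_2$ be distinct circles centred at the origin, and let $\theta_p\in\RR/2\pi\ZZ$ be the argument of $p$. Points $a,b\in\sigma_1$ and $c,d\in\sigma_2$ are cut out by a generalised circle if and only if
\begin{equation}\label{eq:angles}
\theta_a+\theta_b=\theta_c+\theta_d.
\end{equation}

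To recognise cosets we use a weak form of \cite[Proposition~A.5]{GT}. We include the standard proof, whose idea goes back to Fournier \cite{F}.

\begin{lemma}\label{lem:additive}
Let $0<\eta\le1/20$. Let $A,C$ be finite subsets of an abelian group, with $|A|=N\ge1$ and $|C|\le(1+\eta^2)N$. Suppose that $-a-a'\in C$ for all but at most $\eta^2N^2$ pairs $(a,a')\in A^2$. Then there are a finite subgroup $H$ and an element $x$ such that $|A\tri(H+x)|$ and $|C\tri(H-2x)|$ are $O(\eta N)$.
\end{lemma}

\begin{proof}
The average of $|(A+a)\tri(-C)|$ over $a\in A$ is at most $3\eta^2N$. So the set $A'$ of those $a$ for which it is at most $\eta N$ satisfies $|A\setminus A'|\le3\eta N$. Put $H=A'-A'$. The function $\|g\|=|A\tri(A+g)|$ is subadditive, and $\|g\|\le2\eta N$ on $H$. Conversely, if $\|g\|\le N$, then $|A\cap(A+g)|\ge N/2>6\eta N$, so $g\in H$. Hence $H$ is a subgroup. Also
\[N^2\ge\sum_{g\in H}|A\cap(A+g)|\ge(1-\eta)N|H|.\]
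Any $x\in A'$ satisfies $A'\subset H+x$ and $|(A+x)\tri(-C)|\le\eta N$, and the lemma follows.
\end{proof}

\section{Constructions}\label{sec:constr}

A \emph{B\"or\"oczky set} is a projective image of the set formed by the vertices of a regular $m$-gon and the $m$ points at infinity of its chords. It lies on a conic and a disjoint line. In terms of the group $\RR/\ZZ$, it consists of $H+x$ on the conic and $H-2x$ on the line, where $|H|=m$.

A \emph{circular coset} is an inversive image of a set $H+x\subset\sm$, where $\gamma$ is a smooth or acnodal circular cubic, $H$ is a finite subgroup, and $4x-o\in H$. Its curve $\Gamma$ is the image of $\gamma$. Inversion in the acnode turns an acnodal circular cubic into an ellipse, so this covers both cases (ii) and (iii) of \cite[Theorem~1.5]{L+}.

A \emph{double polygon} is an inversive image of the vertex set of two regular $m$-gons inscribed in distinct concentric circles, whose arguments differ by multiples of $\pi/m$. Its curve $\Gamma$ is the image of the two circles. These are the `aligned' and `offset' double polygons of \cite{L+}.

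\begin{lemma}\label{lem:models}
Let $S$ be a circular coset or a double polygon, with $N$ points and curve $\Gamma$. A generalised circle that is not contained in $\Gamma$ and passes through three points of $S$ meets $\Gamma$ only in points of $S$, and in at most four. The number of such generalised circles with exactly three points of $S$ is $\frac12N^2+O(N)$ for a coset and $\frac14N^2+O(N)$ for a double polygon. Only $O(N)$ of the latter generalised circles pass through any given point.
\end{lemma}

\begin{proof}
The first statement follows from \eqref{eq:four} and \eqref{eq:angles}. If there are exactly three points, the generalised circle is tangent to $\Gamma$ at one of them. By the same equations, the generalised circles tangent at $p\in S$ match up in pairs all but $O(1)$ points of the coset, or of the polygon not containing $p$. This gives the two counts. Finally, a point $q\ne p$ lies on only one generalised circle tangent to $\Gamma$ at $p$, and at most $N$ of those counted are tangent at $q$.
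\end{proof}

\section{The dual arrangement}\label{sec:dual}

Let $R$ be a large integer constant, and let $\eps>0$ be sufficiently small in terms of $R$. \emph{Implied constants do not depend on $R$}, which is fixed only at the end of Section~\ref{sec:lines}. Until then we assume that
\begin{equation}\label{eq:standing}
\begin{gathered}
\text{$P$ is a set of $n$ points with at most $Kn$ ordinary lines, $1\le K\le\eps n$,}\\
\text{and no line contains more than $3n/4$ points of $P$.}
\end{gathered}
\end{equation}
In particular, $n$ is large in terms of $R$.

Choose affine coordinates in which the points of $P$ are finite and have distinct first coordinates, and regard $p=(p_1,p_2)$ as the vector $(p_1,p_2,1)$. The \emph{dual line} of $p\in P$ is the great circle $p^*=\{u:\langle p,u\rangle=0\}$ on the unit sphere. The $n$ dual lines cut the sphere into vertices, open edges and faces. A line containing exactly $k\ge2$ points of $P$, which we call a \emph{connecting line}, corresponds to two antipodal vertices of degree $2k$.

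\subsection{Triangular grids}

This subsection follows Melchior's argument and \cite[Sections~3--5]{GT}. Every face $F$ has $|F|\ge3$ sides, and Euler's formula gives
\[\sum_w(\deg w-6)+2\sum_F(|F|-3)=-12.\]
At most $2Kn$ vertices have degree four, so
\begin{equation}\label{eq:melchior}
\sum_{\deg w>6}(\deg w-6)+2\sum_F(|F|-3)\le4Kn.
\end{equation}
In particular, at most $Kn$ lines contain exactly four points of $P$.

Call a vertex \emph{flawed} unless it has degree six and all six faces around it are triangles. Call it \emph{regular} if no flawed vertex can be reached from it along at most $10R$ edges, and \emph{irregular} otherwise. By \eqref{eq:melchior}, the flawed vertices have total degree $O(Kn)$. Every other irregular vertex is joined to a flawed one by a path of at most $10R$ edges whose remaining vertices have degree six. So the irregular vertices have total degree $O(6^{10R}Kn)$. For small $\eps$ it follows that
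\begin{equation}\label{eq:irregular}
\text{the irregular vertices have total degree at most $n^2/R$.}
\end{equation}

We will use the following observation several times. If $f,g,h$ map $\{-R,\dots,R\}$ to an abelian group, and $f(i)+g(j)+h(k)$ is constant for $i+j+k=0$, then $f,g,h$ are arithmetic progressions with the same difference. Indeed, taking $k=-i-1$ gives $f(i+1)-f(i)=g(1)-g(0)$, and the roles of $f,g,h$ can be permuted.

\begin{lemma}\label{lem:grid}
For each regular vertex $w$ there are $6R+3$ distinct points $a_i,b_i,c_i\in P$, $|i|\le R$, and a cubic $\Gamma_w$ with the following properties.
\begin{enumerate}
\item If $i+j+k=0$, then $a_i,b_j,c_k$ lie on a line containing no other point of $P$.
\item The vertex $w$ lies on $a_0^*,b_0^*,c_0^*$. The $2R+1$ consecutive vertices of $b_0^*$ centred at $w$ lie in an open half of $b_0^*$, and correspond in order to the lines $a_ib_0c_{-i}$, $-R\le i\le R$. The analogous statements hold for $a_0^*$ and $c_0^*$.
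\item All $6R+3$ points are smooth points of $\Gamma_w$. Each irreducible component of $\Gamma_w$ is real. A component of degree $d$ contains $d$ of the three families $(a_i)$, $(b_j)$, $(c_k)$, and no point of the others.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the triangular lattice $\{(i,j,k)\in\ZZ^3:i+j+k=0\}$. Since every vertex near $w$ is surrounded by six triangles, we can map the lattice hexagon of radius $2R+1$ into the arrangement, ring by ring, sending the origin to $w$ and preserving the cyclic order of the edges at each vertex. Opposite edges at a vertex of degree six lie on the same dual line. Hence the lattice lines with first coordinate $i$, second coordinate $j$ and third coordinate $k$ are mapped into dual lines $a_i^*$, $b_j^*$ and $c_k^*$.

Take indices of absolute value at most $R$. Two lattice lines from different families cross inside the hexagon, so they give different points. The $2R+1$ vertices in (ii) lie on at most $4R+2$ dual lines besides $b_0^*$, while a closed half of $b_0^*$ meets all $n-1$ of them. So these vertices lie in an open half of $b_0^*$, and the $a_i$ are distinct. The same holds for the other families. This proves (i) and (ii).

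Let $i+j+k=0$ with $|i|,|j|,|k|<R$. Adding to $(i,j,k)$ the cyclic shifts of $(1,-1,0)$ gives three lines as in (i), and subtracting them gives three more. These two triples of lines meet in the nine points whose indices differ by at most one from $i,j,k$ respectively. By Chasles's theorem \cite[Theorem~3.1]{L+}, a cubic through eight of these points contains the ninth. Let $\Gamma_w$ be a real cubic through
\[a_{-1},\ a_0,\ b_{-1},\ b_0,\ b_1,\ c_{-2},\ c_{-1},\ c_0,\ c_1.\]
Using $(0,0,0)$, $(1,0,-1)$, $(0,1,-1)$, $(1,-1,0)$, $(-1,1,0)$, $(-1,0,1)$ in turn, we find that it contains $a_1,a_2,b_2,b_{-2},a_{-2},c_2$. For $t=2,\dots,R-1$ in turn, the cyclic shifts of $\pm(t,-1,1-t)$ then add the points with index $\pm(t+1)$.

No line from (i) is a component of $\Gamma_w$, since the residual conic would then contain more than two further such lines. So each of these lines meets $\Gamma_w$ transversally in three real smooth points. A component of degree $d$ contains exactly $d$ of the three, and is therefore real. By the observation above, its indicator function is an arithmetic progression on each family, and hence is constant on each family.
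\end{proof}

\subsection{A vertex that is typical at all scales}

For a point $u$ of the sphere, let $s_p(u)\in\{-1,0,1\}$ be the sign of $\langle p,u\rangle$, and put
\[d(u,u')=\frac12\sum_{p\in P}|s_p(u)-s_p(u')|.\]
This pseudometric is a version of the crossing distance used by Chazelle and Welzl \cite{CW}. It is at least the number of dual lines strictly separating $u$ from $u'$, and at most the number meeting any given path from $u$ to $u'$. The signs are constant on each edge, so we may speak of distances to edges.

A \emph{flag} is a pair $(p,e)$, where $p\in P$ and $e$ is an edge that is not on $p^*$ but has an endpoint on $p^*$. There are at most $4n^2$ flags. If we start next to an edge $e_0$ of $p^*$ and walk half-way around the sphere, staying very close to $p^*$ on one side, we cross each other dual line once, one at a time. Consequently:
\begin{equation}\label{eq:walk}
\begin{gathered}
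\text{for $t\le n-1$ there are $t$ flags $(p,e)$ with $d(e_0,e)\le t$}\\
\text{whose edges lie on distinct dual lines.}
\end{gathered}
\end{equation}

Given a regular vertex $v$, write $B(r)=\{u:d(v,u)\le r\}$ for integers $r\ge1$. We note two properties of these balls.
\begin{itemize}
\item[(B1)] The shorter arc between two non-antipodal points of $B(r)$ lies in $B(2r)$, because each $s_p$ is monotone along it.
\item[(B2)] All edges at a vertex $w\in B(r)$ lie in $B(3r)$. Indeed, if $w$ is on $k$ dual lines, then $r\ge(k-3)/2$, and these edges are at distance $(k-1)/2\le r+1$ from $w$.
\end{itemize}

\begin{lemma}\label{lem:centre}
There is a regular vertex $v$ such that, for every $r\ge1$, the ball $B(r)$ meets $O(r)$ dual lines and contains $O(r^2/R)$ edges with an irregular endpoint.
\end{lemma}

\begin{proof}
Beck \cite{Be} proved that $n$ points with at most $n-k$ on any line have at least a constant times $kn$ connecting lines. So $P$ has at least $cn^2$ connecting lines, with $c>0$ absolute. Order $P$ by first coordinate. At most $cn^2/2$ pairs are within $cn/2$ places of each other, so at least $cn^2/2$ connecting lines contain two points that are further apart. By averaging, some vertical line splits $P$ into parts $P_1,P_2$ such that at least $c^2n^2/4$ connecting lines meet both parts. For each of these connecting lines, take the vertex $u$ for which $s_p(u)=1$ when $p$ is above the line. Let $V$ be the set of these vertices.

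Define a map from the sphere to $\frac12\ZZ^2$ by
\[\varphi(u)=\frac12\Bigl(\sum_{p\in P_1}s_p(u),\ \sum_{p\in P_2}s_p(u)\Bigr).\]
Clearly $\|\varphi(u)-\varphi(u')\|_\infty\le d(u,u')$. Moreover, $\varphi$ is injective on $V$. (This is the uniqueness of generalised ham-sandwich cuts, as in \cite{BHJ,SZ}.) To see it, take the lines of distinct $u,u'\in V$. On one side of the vertical line they do not meet. Say this is the side of $P_1$, and the line of $u$ is the lower one there. Then $s_p(u)\ge s_p(u')$ for all $p\in P_1$, with strict inequality for a point on the line of $u$.

We now use the Hardy--Littlewood maximal inequality in the following form. Given a multiset of $N$ points in $\RR^2$ and $\tau>0$, only $O(N/\tau)$ points $\zeta\in\frac12\ZZ^2$ have a square $\zeta+[-r,r]^2$, with $r\ge1$ an integer, that contains more than $\tau r^2$ of them. Indeed, choose disjoint squares of this kind greedily, largest first. They satisfy $\sum r^2\le N/\tau$, and their threefold enlargements cover all such $\zeta$.

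Apply this to the points $\varphi(e)$ over all flags $(p,e)$, with $\tau=C$. Apply it also to the points $\varphi(e)$ over all edges $e$ with an irregular endpoint, with $\tau=C/R$. By \eqref{eq:irregular}, this excludes $O(n^2/C)$ vertices of $V$, and at most $n^2/R$ others are irregular. For a large absolute constant $C$, some $v\in V$ remains. For this $v$ and every $r$, the ball $B(r)$ contains the edges of $O(r^2)$ flags, and $O(r^2/R)$ edges with an irregular endpoint.

Finally, suppose that $M$ dual lines meet $B(r)$, where we may assume $r\le n-1$. Each has an edge in $B(3r)$ by (B2). So \eqref{eq:walk} gives $Mr$ flags with edges in $B(4r)$, whence $M=O(r)$.
\end{proof}

We fix this vertex $v$ from now on.

\subsection{Exceptional vertices}

Let $\gamma$ be an irreducible curve of degree at most three. A vertex $w$ is \emph{$\gamma$-exceptional} if it is irregular, or if it is regular and lies on $a^*$ for some $a\in P\cap\gamma$ although $\gamma\not\subset\Gamma_w$. The next lemma allows grids of bounded size to carry information between scales.

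\begin{lemma}\label{lem:exceptional}
For $r\ge R$, the ball $B(r)$ contains $O(r^2/R)$ edges with a $\gamma$-exceptional endpoint, and the $\gamma$-exceptional vertices in $B(r)$ have total degree $O(r^2/R)$.
\end{lemma}

\begin{proof}
The second statement follows from the first by (B2). By Lemma~\ref{lem:centre}, for the first it suffices to show that $B(r+1)$ contains $O(r^2/R)$ regular $\gamma$-exceptional vertices. Each of them lies on $a^*\cap b^*$ for some $a\in P\cap\gamma$ and $b\in P\setminus\{a\}$. There are $O(r)$ choices for $b$; fix one.

Any two vertices of $b^*$ in $B(r+1)$ are joined by an arc of $b^*$ with at most $2r+2$ interior vertices. So all of them are covered by $O(r/R)$ runs of at most $R$ consecutive vertices. Suppose a run contains a regular vertex $w$ with $\gamma\not\subset\Gamma_w$. By Lemma~\ref{lem:grid}, every dual line $a^*\ne b^*$ through a vertex of the run has $a\in\Gamma_w$, and passes through only one vertex of the run. By B\'ezout's theorem, at most nine of these points $a$ lie on $\gamma$. Thus each run contributes at most nine vertices to our count.
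\end{proof}

\section{The structure theorems}\label{sec:structure}

\subsection{A conic or cubic with many points}

\begin{lemma}\label{lem:growth}
If $\Gamma_v$ has an irreducible component $\gamma$ of degree two or three, then $|P\cap\gamma|\ge n/16$.
\end{lemma}

\begin{proof}
Let $N(r)$ be the number of $a\in P\cap\gamma$ such that $a^*$ has an edge in $B(r)$. In the grid at $v$, a dual line with index $i$ has an edge in $B(2|i|+1)$, so $N(R)\ge R/4$. We claim that if $R\le r\le(n-1)/4$ and $N(r)\ge r/4$, then $N(6r)\ge6r/4$.

For each point $a$ counted by $N(r)$, use \eqref{eq:walk} to choose $4r$ flags $(a,e)$ whose edges are in $B(5r)$ and on distinct dual lines. A line contains at most three points of $\gamma$, so each edge occurs in at most six of these flags. By Lemma~\ref{lem:exceptional}, for some $a$ only $O(r/R)\le r$ of the chosen edges have a $\gamma$-exceptional endpoint.

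The remaining edges, at least $3r$ in number, end at regular vertices $w\in a^*$ with $\gamma\subset\Gamma_w$. These vertices correspond to at least $3r/2$ distinct lines through $a$. By Lemma~\ref{lem:grid}(iii), each such line contains a second point of $P\cap\gamma$, whose dual line has an edge at $w$, and hence in $B(5r+2)$. This proves the claim.

Apply the claim to $r=R,6R,6^2R,\dots$. The last admissible $r$ satisfies $24r\ge n$, so $|P\cap\gamma|\ge3r/2\ge n/16$.
\end{proof}

\subsection{Three lines}

\begin{lemma}\label{lem:three}
The cubic $\Gamma_v$ is not a union of three lines.
\end{lemma}

\begin{proof}
Suppose that the families $(a_i),(b_j),(c_k)$ at $v$ lie on lines $L_1,L_2,L_3$. We extend the grid at $v$ to an infinite grid, and obtain a contradiction at the first scale where the arrangement departs noticeably from it.

\medskip\noindent\emph{Coordinates.}
Regard the sphere as the set of rays $u=(u_1,u_2,u_3)$, so that we may change coordinates linearly. If the three lines are concurrent, parametrise them as
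\[[1:0:-s],\qquad[0:1:-s'],\qquad[1:1:s''],\]
so that collinearity means $s+s'+s''=0$. Otherwise parametrise them as
\[[0:1:-s],\qquad[-s':0:1],\qquad[1:-s'':0],\]
so that collinearity means $ss's''=1$. By the observation before Lemma~\ref{lem:grid}, a further change of coordinates makes the parameters of $a_i,b_j,c_k$ equal to $i,j,k$ in the first case and to $q^i,q^j,q^k$ in the second. By Lemma~\ref{lem:grid}(ii), the numbers $1,q,q^2,q^3$ are distinct and in cyclic order on the projective line, so $q>0$ and $q\ne1$. In the two cases respectively, put
\begin{align*}
U&=\{u_3>0\},&(x,y,z)&=\Bigl(\frac{u_1}{u_3},\ \frac{u_2}{u_3},\ -\frac{u_1+u_2}{u_3}\Bigr),\\
U&=\{u_1,u_2,u_3>0\},&(x,y,z)&=\Bigl(\log_q\frac{u_2}{u_3},\ \log_q\frac{u_3}{u_1},\ \log_q\frac{u_1}{u_2}\Bigr),
\end{align*}
with the overall sign chosen so that $v\in U$. This identifies the spherically convex set $U$ with the plane $x+y+z=0$, with $v$ at the origin. We work inside $U$, and use the following properties, which are symmetric in $x,y,z$.
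\begin{itemize}
\item The level sets of $x,y,z$ are exactly the non-empty traces on $U$ of the great circles dual to points of $L_1,L_2,L_3$ respectively.
\item Along an arc of a great circle, each coordinate is constant or strictly monotone.
\item Translations are induced by linear maps, so they preserve arcs of great circles.
\end{itemize}

For integers $i$, call $X_i=\{x=i\}$, $Y_i=\{y=i\}$ and $Z_i=\{z=i\}$ the \emph{grid lines} of index $i$. Points with integer coordinates are \emph{grid points}. A dual line is \emph{foreign} if its trace on $U$ is not a grid line. Say that $X_i$ is \emph{sound} if, among the level sets $\{x=t\}$ with $|t-i|\le1$, exactly $X_{i-1},X_i,X_{i+1}$ lie on dual lines. Define soundness of $Y_i$ and $Z_i$ in the same way. Let $D_m$ be the convex hexagon $|x|,|y|,|z|\le m$.

By Lemma~\ref{lem:grid}(ii), the vertices on $X_0$, $Y_0$ and $Z_0$ within $D_R$ are exactly the grid points there, and each lies on three dual lines. So all grid lines of index less than $R$ in absolute value are sound.

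Let $h(m)$ be the number of unsound grid lines meeting $D_m$, and put $\mu=R^{-1/2}$. Only finitely many grid lines are sound, so there is a least positive integer $m_0$ with $h(m_0)\ge\mu m_0$. Then $m_0\ge R$, and
\begin{equation}\label{eq:unsound}
h(m)\le\mu m+6\le2\mu m\qquad(R\le m\le m_0).
\end{equation}
By symmetry, we may assume that at least $\mu m_0/3$ of the lines $Z_k$ with $|k|\le m_0$ are unsound.

Call a vertex \emph{exceptional} if it is $L_1$-, $L_2$- or $L_3$-exceptional. If a non-exceptional vertex $w$ lies on a sound $X_i$, then $L_1\subset\Gamma_w$. So by Lemma~\ref{lem:grid},
\begin{equation}\label{eq:neighbour}
\text{every neighbour of $w$ lies on the dual line of a point of $P\cap L_1$.}
\end{equation}
The analogous statements hold for $Y_j$ and $Z_k$.

\medskip\noindent\emph{Step 1. Let $w=(i,j,k)$ be a non-exceptional vertex with $X_i$ and $Y_j$ sound. Either the third dual line through $w$ is $Z_k$, and $Z_k$ is sound, or it passes through $(i+t,j+t,k-2t)$ for all $t\in\ZZ$.}

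The quadrilateral $|x-i|,|y-j|\le1$ is bounded by dual lines, so it contains the six neighbours of $w$. By \eqref{eq:neighbour} and soundness, they are grid points. In the coordinates $(x,y)$, four of them are $(i\pm1,j)$ and $(i,j\pm1)$. By monotonicity, the other two are opposite corners of the quadrilateral.

If they are $(i-1,j-1)$ and $(i+1,j+1)$, translation invariance gives the second alternative. Otherwise the third dual line is $Z_k$. The faces at $w$ are triangles, so $Z_{k-1}$ and $Z_{k+1}$ also lie on dual lines. Since $w$ is the only vertex of $X_i$ strictly between them, $Z_k$ is sound.

\medskip\noindent\emph{Step 2. Let $R\le m\le m_0$, and let $J\subset D_m$ be an arc of a foreign line containing $e(J)$ exceptional vertices. Let $|J|$ be the largest of the variations of $x,y,z$ along $J$. Then $|J|=O(\mu m+e(J))$.}

The coordinates are monotone along $J$ and sum to zero. By symmetry, we may assume in this step that $x$ increases while $y$ and $z$ do not, so that $|J|$ is the variation of $x$. Consider a subarc $J'$ on which $x$ runs from $i$ to $i+2$, where $i$ is an even integer. Suppose that $J'$ contains no exceptional vertex and meets no unsound grid line. Applying \eqref{eq:neighbour} at $x=i$ and at $x=i+1$ shows that $x$ is an integer at every vertex of $J'$. One of the other coordinates, say $y$, decreases by at least $1$ along $J'$, so $J'$ crosses some $Y_j$. The crossing is a vertex, hence a grid point, and Step~1 applies to it. The first alternative is impossible because our line is foreign, and the second because $y$ decreases as $x$ increases.

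So each of these subarcs contains an exceptional vertex or meets an unsound grid line. There are at least $|J|/2-2$ subarcs, and each vertex or grid line meets at most two of them. Now use \eqref{eq:unsound}.

\medskip\noindent\emph{Step 3. For $R\le m\le m_0$, at most $30m$ dual lines meet the convex set}
\[G_m=\{|x|\le0.9m,\ |y|\le0.9m,\ |z|\le m\}.\]
\emph{In particular, $G_m\subset B(30m)$.}

A great circle that meets the convex hull of a connected subset of $U$ meets the subset itself. For $m=R$, apply this to $(X_0\cup Y_0\cup Z_0)\cap D_R$, which has convex hull $D_R$ and meets $6R+3$ dual lines.

Now let $m>R$, and assume that $G_{m-1}\subset B(30m)$. For each foreign line $\ell$ meeting $D_m\cap B(50m)$, let $J_\ell$ be the smallest arc in $U$ containing $\ell\cap D_m\cap B(50m)$. There are $O(m)$ such arcs by Lemma~\ref{lem:centre}, and they lie in $D_m\cap B(100m)$ by (B1). Step~2 and Lemma~\ref{lem:exceptional} give
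\[\sum_\ell|J_\ell|=O(\mu m^2+m^2/R)=O(\mu m^2).\]
Call the intersection of $D_m$ with a level set of a coordinate a \emph{good segment} if it contains no vertex, lies on no dual line, and meets at most $m$ of the arcs $J_\ell$. By the last estimate, for each coordinate the levels that are not good have Lebesgue measure $O(\mu m)<m/20$.

Inside $B(50m)$, a good segment is crossed by at most $2(2m+1)+m\le6m$ dual lines. If it contains a point of $B(40m)$, then it is crossed by at most $6m$ dual lines altogether. Otherwise the $6m+1$ crossings nearest to that point along the segment would all lie in $B(50m)$.

Choose a good segment on which $z$ is constant, with level in $[0,m/20]$. It meets $G_{m-1}$, so it is crossed by at most $6m$ dual lines and lies in $B(36m)$. For each of $x$ and $y$, choose two good segments, with levels in $[0.9m,0.95m]$ and $[-0.95m,-0.9m]$. These four segments meet the first one, so each is also crossed by at most $6m$ dual lines. The union of the five segments is connected. The last four, together with $z=\pm m$, bound a convex polygon that contains $G_m$ and has all its corners on those four segments. So the convex hull of the union contains $G_m$, and at most $30m$ dual lines meet $G_m$.

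\medskip\noindent\emph{Step 4. The contradiction.}

Take $m=m_0$. By Step~3 and Lemma~\ref{lem:exceptional}, the set $G_m$ contains $O(\mu^2m^2)$ exceptional vertices. So some unsound $Z_k$ with $|k|\le m$ contains only $O(\mu m)$ of them. This grid line has at least $0.8m-1$ grid points in $G_m$. By \eqref{eq:unsound}, Step~1 applies to all but $O(\mu m)$ of these, and since $Z_k$ is unsound, it gives the second alternative. The values of $x-y$ at these points are distinct integers in $[-1.8m,1.8m]$. Hence there are at least $m/2$ integers $t$ with $|t|\le1.7m$ such that all grid points with $x-y=t$ lie on one dual line.

For each such $t$, at least $0.1m-1$ of these grid points have $|z|\le0.1m$, and so belong to $G_m$. By \eqref{eq:unsound}, all but $2\mu m$ of them lie on three sound grid lines, and therefore on at least four dual lines. Thus $G_m$ contains at least $m^2/25$ irregular vertices. For large $R$ this contradicts the bound $O(\mu^2m^2)$.
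\end{proof}

\subsection{Proof of the structure theorem for lines}\label{sec:lines}

We continue to assume \eqref{eq:standing}. By Lemmas~\ref{lem:growth} and~\ref{lem:three}, there is an irreducible conic or cubic $\gamma$ such that $Q=P\cap\gamma$ has at least $n/16$ points. Call a connecting line \emph{exceptional} if one of its two vertices is $\gamma$-exceptional. The ball $B(n)$ is the whole sphere, and a line contains at most three points of $Q$. So by Lemma~\ref{lem:exceptional}, only $O(n^2/R)$ pairs in $Q\times P$ span exceptional lines. Fix $a\in Q$ such that the exceptional lines through $a$ contain $O(n/R)$ points of $P$ in total.

\paragraph{Almost all points lie on a cubic.}
If $\gamma$ is a cubic, then all points of $P$ on the other connecting lines through $a$ are smooth points of $\gamma$. In this case put $A=C=P\cap\sm$.

Suppose that $\gamma$ is a conic. Take a non-exceptional connecting line through $a$, and label the grid at one of its vertices so that $a_0=a$, the $a_i$ and $b_j$ lie on $\gamma$, and the $c_k$ lie on a line $L$. The pencil of lines through $b_0$ parametrises $\gamma$. So by Lemma~\ref{lem:grid}(ii), the points $a_{-2},\dots,a_2$ are consecutive in the cyclic order of $Q\setminus\{b_0\}$ along $\gamma$. Unless $b_0$ is within two places of $a$ in the cyclic order of $Q$, this sequence is determined by $a$ up to reversal.

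The $a_i$ form an arithmetic progression in the group of $\gamma\cup L$. Hence $L$ passes through the two distinct points
\[a_{-2}a_1\cap a_{-1}a_0\qquad\text{and}\qquad a_{-1}a_2\cap a_0a_1.\]
So $L$ is the same for all but at most four of the non-exceptional connecting lines through $a$. For this $L$, put $A=Q\setminus L$ and $C=(P\cap L)\setminus\gamma$. The lines through $a$ split all but $O(n/R)$ points of $P$ into pairs, with one point in $A$ and one in $C$.

In both cases $|P\setminus(A\cup C)|=O(n/R)$ and $|C|=|A|+O(n/R)$.

\paragraph{Almost all points lie in cosets.}
If $p,p'\in A$ are distinct and $-p-p'\notin C$, then the line $pp'$ is ordinary or contains a point of $P\setminus(A\cup C)$. There are $O(n^2/R)$ such pairs. So Lemma~\ref{lem:additive} applies with $\eta=O(R^{-1/2})$, and gives a finite subgroup $H$ and an element $x$.

If $\gamma$ is a cubic, then $H+x$ and $H-2x$ intersect, so $3x\in H$. Since $|H|>2$, the cubic is smooth or acnodal. Put $S=H+x$. If $\gamma$ is a conic, then $|H|>2$ forces the group to be $\RR/\ZZ$. Let $S$ be the B\"or\"oczky set formed by $H+x$ on $\gamma$ and $H-2x$ on $L$. In both cases $|P\tri S|=O(R^{-1/2}n)$ and $|P\cap S\cap\gamma|\ge0.4n$.

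\paragraph{Only $O(K)$ points differ.}
Let $q\in P\tri S$. At least $n/8$ lines join $q$ to points of $P\cap S\cap\gamma$. Discard those tangent to $\gamma$ at a smooth point, of which there are at most six, and those containing another point of $P\tri S$. At least $n/10$ lines remain. By the group law, each contains exactly one or three points of $S$, and three if $q\in S$. So each contains exactly two or four points of $P$. Different points $q$ give different lines, and by \eqref{eq:melchior} there are at most $2Kn$ such lines. Therefore $|P\tri S|\le20K$.

\medskip
Now fix $R$ and $\eps$ so that all the preceding arguments hold. It remains to consider sets that fail \eqref{eq:standing}. If $K>\eps n$, then $P$ differs from the empty set in $O(K)$ points. If a line contains all but $k$ points of $P$, where $k\le n/4$, then each of these $k$ points is joined to points of $P$ on the line by at least $n-2k\ge n/2$ ordinary lines. Hence $k\le2K$. This proves Theorem~\ref{thm:lines}.\hfill$\blacksquare$

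\subsection{Proof of the structure theorem for circles}

As in \cite{L+}, we invert in two different points of the set. Let $P$ have $n$ points and at most $Kn^2$ ordinary generalised circles. We may assume that $K/n$ is less than a small absolute constant, as otherwise the conclusion is trivial.

Call a point of $P$ \emph{light} if it lies on at most $30Kn$ ordinary generalised circles. All but at most $n/10$ points are light. If an inversive map sends a light point to $\infty$, then the images of the other points span at most $30Kn$ ordinary lines. By Theorem~\ref{thm:lines}, all but $O(K)$ of them then lie on a curve of degree at most three.

We may assume that $\infty$ is a light point of $P$. Then $P\setminus\{\infty\}$ differs in $O(K)$ points from a set $S$ as in Theorem~\ref{thm:lines}. If $S$ is collinear, we are done.

Suppose that $S=H+x$ lies on an irreducible cubic $\gamma$. Choose a finite light point $q\in S$. The irreducible curve $I_q(\gamma)$ shares $n-O(K)$ points with a curve of degree at most three, so it is not a quintic. By Lemma~\ref{lem:inv}(ii), $\gamma$ is circular. If $4x-o\in H$, then $S$ is a circular coset. Otherwise, by \eqref{eq:four}, no generalised circle contains four points of $S$.

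Suppose that $S$ is a B\"or\"oczky set, with $m$ points $S_1$ on a conic $\sigma$ and $m$ points $S_2$ on a disjoint line $L$. Inverting in a finite light point of $S_2$ shows in the same way, by Lemma~\ref{lem:inv}(i), that $\sigma$ is a circle. Identify the point at infinity of $L$ with $\infty$. Send $\sigma$ and $L$ to circles centred at the origin, let $p$ be the image of $\infty$, and let $\Theta_1,\Theta_2$ be the sets of arguments of the images of $S_1,S_2$. Every chord or tangent at points of $S_1$ meets $L$ in $S_2$, so \eqref{eq:angles} gives
\[\Theta_1+\Theta_1\subset\Theta_2+\theta_p.\]
Since $|\Theta_1|=|\Theta_2|=m$, both sets are cosets of the subgroup of order $m$. If $\Theta_1+\Theta_1=\Theta_2+\Theta_2$, then $S$ is a double polygon. Otherwise these two cosets are disjoint, and by \eqref{eq:angles} no generalised circle through two points of $S_1$ and one of $S_2$ contains a fourth point of $S$.

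In either case, if $S$ is not a model, then at least $n^3/20$ triples of $P\cap S$ span generalised circles with no fourth point of $S$. Each point of $P\setminus S$ lies on at most $n^2$ of these. So $P$ has at least $n^3/20-O(Kn^2)>Kn^2$ ordinary generalised circles, a contradiction.

For the converse we may assume $K\le n$. Let $P$ differ in $O(K)$ points from a model $S$. By Lemma~\ref{lem:models}, $S$ has $O(n^2)$ ordinary generalised circles. Every other ordinary generalised circle of $P$ passes through a point of $P\tri S$, and each such point lies on at most $n^2$ of them. This proves Theorem~\ref{thm:circles}.\hfill$\blacksquare$

\section{Near-extremal configurations}\label{sec:extremal}

\subsection{Ordinary circles}

We extend the counting in \cite[Section~6]{L+} to an unbounded number of added and removed points. Unlike in \cite[Lemma~6.4]{L+}, points added on the two circles of a double polygon are treated separately, since they contribute less. We use the following case of a theorem of Raz, Sharir and de Zeeuw \cite[Theorem~6.1]{RSZ}: a set of $N$ points on an irreducible quartic, or on two circles, contains $O(N^{11/6})$ collinear triples of distinct points.

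\begin{lemma}\label{lem:count}
Let $P\subset\RR^2$ have $n$ points, and let $S$ be a model on a curve $\Gamma$, with $S=P\cap\Gamma$ if $\Gamma$ is a generalised circle. Suppose that $k=1+|P\tri S|$ is $O(n)$. Then $P$ spans $wn^2+O(k^2n+kn^{11/6})$ ordinary circles, where $w$ is as in Theorem~\ref{thm:main}.
\end{lemma}

\begin{proof}
Put $N=|S|=n+O(k)$ and $E=(P\tri S)\cup\{\infty\}$. Only $O(k^2n)$ generalised circles contain two points of $E$ and a further point of $P\cup S$. We ignore these, and those contained in $\Gamma$. The remaining ordinary circles of $P$ are exactly the generalised circles of the following three types.

\emph{No point of $E$, and exactly three points of $S$.} By Lemma~\ref{lem:models}, there are $\frac12N^2+O(kn)$ of these for a coset and $\frac14N^2+O(kn)$ for a double polygon. There are none if $\Gamma$ is a generalised circle.

\emph{One finite point $q\in S\setminus P$, and exactly three other points of $S$.} By Lemma~\ref{lem:models}, in a coset all but $O(N)$ pairs of $S\setminus\{q\}$ lie on a $4$-point generalised circle through $q$, and each of these contains three pairs. This gives $\frac16N^2+O(N)$ for each $q$. In a double polygon there is one for all but $O(N)$ pairs of the polygon not containing $q$, which gives $\frac18N^2+O(N)$.

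\emph{One point $q\in P\setminus S$, and exactly two points of $S$.} We count the pairs of $S$ whose generalised circle through $q$ has no third point of $S$. If $q\in\Gamma$, then by Lemma~\ref{lem:models} all pairs qualify, except those on the same circle of a double polygon as $q$. This gives $\frac12N^2+O(N)$ for a coset and $\frac38N^2+O(N)$ for a double polygon. Now let $q\notin\Gamma$. If $\Gamma$ is a generalised circle, all pairs qualify. Otherwise, sending $q$ to $\infty$ turns $\Gamma$ into two circles or, by Lemma~\ref{lem:inv}(i), an irreducible quartic. So the theorem of Raz, Sharir and de Zeeuw gives $\frac12N^2+O(N^{11/6})$.

The total is $wN^2+O(k^2n+kn^{11/6})$, and $wN^2=wn^2+O(k^2n)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The set $P$ has at most $t+n^2/6\le Kn^2$ ordinary generalised circles, and $K=O(n)$. Theorem~\ref{thm:circles} gives a model $S$ with $|P\tri S|=O(K)$. If $\Gamma$ is a generalised circle, replace $S$ by $P\cap\Gamma$. Part (i) now follows from Lemma~\ref{lem:count}.

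For (ii), note that $\Gamma$ is a bicircular quartic, so we may assume $b\ge1$. Then $w\ge b/2\ge1/2$. Part (i) gives $t/n^2=w+o(1+t/n^2)$, so $b\le2w=(2+o(1))t/n^2$.

To see that the constant is sharp, take a circular coset whose curve $\Gamma$ is an irreducible quartic, and add $b$ points off $\Gamma$, where $b\to\infty$ and $b=o(n)$. By Lemma~\ref{lem:count}, $t=(\frac12+o(1))bn^2$. By B\'ezout's theorem, every bicircular quartic misses at least $b$ points of this set.
\end{proof}

\subsection{Four-point circles}

\begin{proof}[Proof of Theorem~\ref{thm:orchard}]
Each $4$-point generalised circle accounts for four of the $\binom n3$ triples of the given set $P$. So $P$ has at most $4Kn^2$ ordinary generalised circles, and by Theorem~\ref{thm:circles} it differs in $O(K)$ points from a model $S$. We may assume that $K/n$ is small, as otherwise $P$ differs in $O(K)$ points from a one-point coset.

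The points of $P\tri S$ lie on $O(Kn^2)$ of the $4$-point generalised circles of $P$. A subset of a generalised circle has at most one $4$-point generalised circle, and a double polygon with $2m$ points has at most $\frac m2\binom m2+2$. So if $S$ is not a circular coset, then $P$ has at most $\frac1{32}n^3+O(Kn^2)$ of them, contrary to the hypothesis.
\end{proof}

\end{document}
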